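\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}[theorem]
\renewcommand{\theclaim}{\arabic{claim}}

\newcommand{\fotc}{\ensuremath{\mathrm{FO(TC^1)}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Dn}{\mathsf{D}}
\newcommand{\Up}{\mathsf{U}}
\newcommand{\lp}[1]{\langle #1\rangle}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\SR}{S_{\rightarrow}}
\newcommand{\SL}{S_{\leftarrow}}

\title{Undecidability theorems for $\mathrm{FO(TC)}$\\ and streaming validation on trees}
\author{Claude}
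\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove three results about finite ordered trees.
\begin{enumerate}[(1)]
\itemsep 0pt
\item \textit{Complete additivity of tree walks}: on suitably padded trees, the
behaviour of a nondeterministic tree-walking automaton is completely additive in
each subtree. As a consequence it is a product in a finite group.
\item \textit{Definability in transitive-closure logic}: it is undecidable
whether a regular tree language is definable in \fotc. The same holds for every
class between deterministic one-pebble automata and \fotc.
\item \textit{Streaming validation}: it is undecidable whether a finite
automaton, reading the tags of a well-formed document, can check membership in a
given regular tree language. This settles the weak validation problem of
Segoufin and Vianu for regular tree languages.
\end{enumerate}

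\noindent\textbf{Keywords:} transitive-closure logic, complete additivity,
tree-walking automata, pebble automata, streaming validation, finite quotients of
groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Several natural formalisms on trees define only some of the regular languages.
Each of them has a \emph{definability problem}: given a tree automaton, decide
whether its language can be defined in the formalism. We study this problem for
formalisms whose recursion follows one path of computation at a time. We show
that it encodes the question whether a finitely presented group has a nontrivial
finite quotient.

\paragraph{Complete additivity of tree walks.}
The logic \fotc\ extends first-order logic with the reflexive-transitive closure
of definable binary relations. Carreiro~\cite{Car15} identified the property that
singles it out among fixpoint logics. Its fixpoints are those of \emph{completely
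additive} maps, that is, maps which preserve unions of non-empty families. Each
element of such a fixpoint is justified by a single chain, and completely additive
one-step formulas have normal forms in which each disjunct uses at most one
recursive witness.\footnote{The manuscript~\cite{Car15} carries a warning about a
gap in its Section~6. We take our ideas from its Sections~3 and~4, and prove the
statements that we need.}

We apply this idea to the map that computes the behaviour of a tree-walking
automaton on a tree from its behaviours on the two subtrees. In general this map is
not additive, because one run may enter a subtree many times. We show that it
becomes completely additive in each argument once the edges are padded with a
suitable context. It then has a normal form with two non-constant disjuncts: cross
the left subtree and then the right one, or do the opposite. Following maximal
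witnesses through this normal form shows that the automaton only multiplies
permutations (Theorem~\ref{thm:nf}).

\paragraph{Definability in transitive-closure logic.}
Boja\'nczyk and Colcombet proved that tree-walking automata do not recognise all
regular languages~\cite{BC08}. This was extended to automata with nested
pebbles in~\cite{BSSS06}, and to \fotc\ by ten Cate and Segoufin~\cite{tCS10}.
These theorems leave open whether one can tell which regular languages are
definable. The closest result we know of is due to Boja\'nczyk~\cite{Boj17}, who
builds on Kopczy\'nski~\cite{Kop16}: it is undecidable whether \emph{two} regular
languages can be \emph{separated} by a deterministic tree-walking automaton.
Definability is the special case of a language and its complement, so that result
does not settle it. Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $\mathcal C$ be a class of languages of finite binary trees. Suppose that
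$\mathcal C$ contains the languages of deterministic one-pebble automata, and that
all its members are definable in \fotc. Then it is undecidable whether a given
regular tree language belongs to $\mathcal C$.
\end{theorem}

The theorem applies to \fotc, to nested tree-walking automata and to Regular
XPath(W), which are equivalent~\cite{tCS10}. By~\cite{EH07} it also applies to the
deterministic and the positive fragment of \fotc, and to deterministic and
nondeterministic automata with $k$ nested pebbles, for each $k\geq1$.

The languages in the proof are simple. Given a finite partial multiplication table
$B$ (Definition~\ref{def:table}), let $L_B$ consist of the bracketed products that
evaluate to $1$.

\begin{theorem}\label{thm:tables}
Let $B$ be a table with at least two elements.
\begin{enumerate}[(i)]
\itemsep 0pt
\item If $B$ embeds in a finite group, then a deterministic one-pebble automaton
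recognises $L_B$.
\item If every homomorphism from $B$ to a finite group is trivial, then $L_B$ is
not definable in \fotc.
\end{enumerate}
\end{theorem}

\paragraph{Streaming validation.}
An unranked ordered tree can be written as a \emph{document}, a word of matching
opening and closing tags. A tree language $L$ is \emph{streamable} if some finite
word automaton accepts the document of a tree exactly when the tree is in $L$.
Nothing is required on words that are not documents. Segoufin and
Vianu~\cite{SV02} raised the question whether streamability is decidable, now known
as the weak validation problem. There are partial results for
DTDs~\cite{SV02,SS07}, for languages defined by a condition on
branches~\cite{BMP21}, and for the variant in which closing tags need not match
opening ones~\cite{BLS06}. The groups used for Theorem~\ref{thm:main} also answer
this question.

\begin{theorem}\label{thm:stream}
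It is undecidable whether a given regular tree language is streamable.
\end{theorem}

Two published results are used without proof, Facts~\ref{fact:xpath}
and~\ref{fact:slob}.

\section{Preliminaries}

Relations are composed from left to right, and composition is written as
juxtaposition. We use two elementary facts. If $e$ is an idempotent in the minimal
ideal of a finite semigroup $M$, then $eMe$ is a group with identity $e$. If $\tau$
is an automorphism of a finite poset and $p\leq\tau(p)$ or $\tau(p)\leq p$, then
$\tau(p)=p$.

\subsection{Terms, contexts and tables}

A \emph{term} over a finite set $B$ is a finite ordered tree whose leaves are
labelled by elements of $B$ and whose inner nodes are unlabelled and have two
children. We write $x\cdot y$ for the term with immediate subterms $x$ and $y$. A
\emph{context} is a term with at least one inner node, in which some leaves are
replaced by holes~$\Box$. Holes are numbered from left to right. For unary
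contexts, $gh$ is the result of putting $h$ in the hole of $g$.

\begin{definition}\label{def:table}
Let $B$ be a finite set with an element $1$ and a partial binary operation. A term
has \emph{value} $b$ if its bottom-up evaluation is defined at every node and
yields $b$. An \emph{involution} is an element $s$ with $ss=1$. We call $B$ a
\emph{table} if for every $b\in B$:
\begin{description}
\itemsep 0pt
\item[(unit)] $1b=b1=b$;
\item[(inverse)] $b\bar b=1$ for some $\bar b\in B$;
\item[(generation)] $b$ is the value of a term whose leaves are involutions.
\end{description}
The regular language $L_B$ consists of the terms of value $1$. A
\emph{homomorphism} from $B$ to a group is a map that preserves all defined
products. It is an \emph{embedding} if it is injective, and \emph{trivial} if it
is constantly $1$.
\end{definition}

\subsection{Transitive-closure logic and pebble automata}

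We interpret \fotc\ on terms, with relations for the left child, the right child
and the leaf labels. Transitive closures may have parameters. The node and path
expressions of \emph{Regular XPath(W)} are
\[
\varphi::=b\mid\neg\varphi\mid\varphi\wedge\varphi\mid\exists\gamma\mid
\mathsf W\varphi,
\qquad
\gamma::={\downarrow}\mid{\uparrow}\mid{\rightarrow}\mid{\leftarrow}\mid
\varphi?\mid\gamma;\gamma\mid\gamma\cup\gamma\mid\gamma^*.
\]
Path expressions are read as in PDL, with steps to a child, the parent, the next
sibling and the previous sibling. The expression $\exists\gamma$ holds at a node if
a $\gamma$-path starts there. The expression $\mathsf W\varphi$ holds at a node if
$\varphi$ holds at the root of its subtree, taken as a tree on its own.

\begin{fact}[\cite{tCS10}]\label{fact:xpath}
On finite sibling-ordered trees, every sentence of \fotc\ is equivalent to a node
expression of Regular XPath(W) evaluated at the root.
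\end{fact}

A \emph{deterministic one-pebble automaton} has finitely many states and moves along
the edges of the tree. It sees the label and child number of the current node, and
whether the pebble lies there. It can drop and lift the pebble at the current
node~\cite{EH07,BSSS06}.

\subsection{Walkers and diagrams}

The following presentation of nondeterministic tree-walking automata omits initial
and final states.

\begin{definition}
A \emph{walker} consists of a finite set $Q$, a binary relation $\delta$ on
$Q\times\{0,1,2\}$, and a binary relation $\delta_b$ on $Q$ for each $b\in B$.

It turns a term or context into a directed graph, with a copy of $Q$ at every node,
holes included. An inner node contributes the arcs $\delta$, where $0$ stands for
the node and $1,2$ for its children. A leaf labelled $b$ contributes the arcs
$\delta_b$. The \emph{diagram} is the reflexive reachability relation of this
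graph, restricted to the copies of $Q$ at the root and the holes. We write
$C\equiv C'$ if $C$ and $C'$ have the same diagram.
\end{definition}

The diagram of a composite is a monotone function of the diagrams of its parts.
For a unary context, the root-to-root pairs of the diagram are its \emph{upper
loops}, and the hole-to-hole pairs are its \emph{lower loops}.

\subsection{Frames}

A \emph{stock} is a non-empty set $\T$ of terms closed under $\cdot$. A
\emph{$\T$-context} is a context whose maximal hole-free subterms are in $\T$.

In this subsection $\equiv$ may be any \emph{finite congruence}. By this we mean an
equivalence on terms and on unary contexts which has finitely many classes, and is
preserved when a subterm or unary subcontext is replaced by an equivalent one.

\begin{definition}
A \emph{frame} for $\T$ is a triple $(e,m,u)$ such that:
\begin{itemize}
\itemsep 0pt
\item $e$ is a unary $\T$-context, whose class is an idempotent in the minimal
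ideal of the semigroup of classes of unary $\T$-contexts;
\item $m$ is a binary $\T$-context of the form $e(C(e,e))$;
\item $u\in\T$ satisfies $u\equiv e(u)$ and $m(u,\Box)\equiv m(\Box,u)\equiv e$.
\end{itemize}
We write $H$ for the group of classes of the contexts $ege$, where $g$ is a unary
$\T$-context. Elements of $H$ are identified with representatives of this form.
\end{definition}

Note that $m(x,\Box)$ and $m(\Box,x)$ belong to $H$ for every $x\in\T$.

\begin{lemma}\label{lem:frame}
Every stock has a frame.
\end{lemma}
\begin{proof}
Choose $e$ as required and any $t\in\T$. Put $o:=e(t)$ and
$m_0:=e(e(\Box)\cdot e(\Box))$. The contexts $\lambda:=m_0(o,\Box)$ and
$\rho:=m_0(\Box,o)$ are in $H$. Let $m:=m_0(\rho^{-1},\lambda^{-1})$ and
$u:=m_0(o,o)$. Then $\rho^{-1}(u)\equiv o\equiv\lambda^{-1}(u)$. Hence
$m(u,\Box)\equiv\lambda\lambda^{-1}\equiv e$ and
$m(\Box,u)\equiv\rho\rho^{-1}\equiv e$.
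\end{proof}

\section{Walkers, additivity and normal forms}\label{sec:add}

In this section we fix a walker, a stock $\T$, and a frame $(e,m,u)$ for equality
of diagrams. A term $x$ is \emph{stable} if $x\equiv e(x)$. Stable terms need not
belong to $\T$.

\subsection{One-step additivity}

We measure reachability after surrounding each piece with auxiliary copies of $e$.
This gives the following relations on $Q$, for stable $x$, for $h\in H$ and for
$i,j\in\{0,1,2\}$.

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
\textbf{Relation}&\textbf{Reachability}&\textbf{Inside}\\
\hline
$\varepsilon$&from the node between the two factors to itself&$ee$\\
$\lp x$&from the root of $x$ to itself&$e(x)$\\
$\Dn_h$&from the root of $h$ to its hole&$ehe$\\
$\Up_h$&from the hole of $h$ to its root&$ehe$\\
$R_{ij}$&from $i$ to $j$ in $m$ (root $0$, holes $1,2$)&$e(m(e,e))$\\
\hline
\end{tabular}
\end{center}
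We abbreviate $E:=\Dn_e$ and $F:=\Up_e$. All these relations depend only on
$\equiv$-classes.

\begin{remark}[Gluing]
The auxiliary copies of $e$ matter only through their loops. So a witnessing path
can be reproduced around any occurrence of the piece in a larger tree, provided
that the part above has at least the lower loops of $e$, and the parts below have at
least its upper loops. Concatenating such paths and simplifying by $\equiv$ yields
inclusions between relations. We say that these hold \emph{by gluing}.
\end{remark}

\begin{lemma}\label{lem:add}
Let $g,h\in H$, and let $x,y$ be stable.
\begin{enumerate}[(i)]
\itemsep 0pt
\item $h$ has the same upper loops and the same lower loops as $e$.
\item $\Dn_{gh}=\Dn_g\Dn_h$, \ $\Up_{gh}=\Up_h\Up_g$, \ and \
$\Dn_h\varepsilon\Up_h\subseteq\varepsilon$.
\item $\lp{h(x)}=\varepsilon\cup\Dn_h\lp x\Up_h$.
\item If $x,y\in\T$, then
\[
\lp{m(x,y)}=\varepsilon\ \cup\ R_{01}\lp xR_{12}\lp yR_{20}\ \cup\
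R_{02}\lp yR_{21}\lp xR_{10}.
\]
The inclusion $\supseteq$ holds for all stable $x,y$.
\item If $\lp x\subseteq\lp y$, then the diagram of $x$ is included in that of $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The context $h\equiv eh$ has all upper loops of $e$, and $e\equiv hh^{-1}$ has
all upper loops of $h$. Lower loops are symmetric.

(ii) By (i), reachability between the two ends of $g$ is the same in $eghe$ as in
$ege$, and likewise for $h$. A path between the two ends of $gh$ passes through the
node between $g$ and $h$. This gives the equations. By (i) again, reachability at
the root of $h$ in $ehe$ is $\varepsilon$, which gives the inclusion.

(iii) The inclusion $\supseteq$ holds by gluing. Take a path witnessing a pair of
$\lp{h(x)}$. If it uses no arc of $x$, the pair is in $\varepsilon$. Otherwise cut
it before the first and after the last arc of $x$. The middle part is in $\lp x$,
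because $eh$ has the lower loops of $e$.

(iv) Again $\supseteq$ holds by gluing. Let $x,y\in\T$ and take a path witnessing a
pair outside $\varepsilon$. Since $m(x,\Box)$ and $m(\Box,y)$ are in $H$, item (i)
shows that every path witnessing this pair uses arcs of both $x$ and $y$. Suppose
that ours uses an arc of $x$ first.

The part from the first to the last arc of $x$ is in $\lp x$, because the context
above $x$ is in $H$. Replace that part by a path inside $x$ and the copy of $e$
above it. The remainder has no arc of $x$, and must contain an arc of $y$. Cutting
it before the first and after the last such arc puts the pair in
$R_{01}\lp xR_{12}\lp yR_{20}$. The other case is symmetric.

(v) In a path of $e(x)$, each excursion into $x$ can be replaced by a path of
$e(y)$. Now use stability.
\end{proof}

The right-hand sides of (iii) and (iv) are completely additive in $\lp x$, and that
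of (iv) also in $\lp y$. A pair of the composite thus needs only one pair from each
argument.

We record further inclusions that hold by gluing. The \emph{mirror image} of a
statement is obtained by exchanging the two holes of $m$. For stable $x\in\T$ and
$\lambda:=m(x,\Box)$ we have the following, together with their mirror images:
\begin{gather}
R_{02}\cup R_{01}\lp xR_{12}\subseteq\Dn_\lambda,\qquad
R_{20}\cup R_{21}\lp xR_{10}\subseteq\Up_\lambda,\label{eq:through}\\
R_{01}\lp xR_{10}\subseteq\varepsilon,\qquad
R_{ij}\,\varepsilon R_{jk}\subseteq R_{ik},\label{eq:turn}\\
ER_{01}E\subseteq R_{01},\quad R_{01}E\subseteq R_{01},\quad
FR_{12}E\subseteq R_{12},\quad
FR_{10}\subseteq R_{10},\quad FR_{10}F\subseteq R_{10}.\label{eq:absorb}
\end{gather}
The first inclusion in~\eqref{eq:turn} also uses Lemma~\ref{lem:add}(i). Taking
$x=u$ in~\eqref{eq:through} gives $R_{01},R_{02}\subseteq E$ and
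$R_{10},R_{20}\subseteq F$.

\subsection{Critical pairs}

Call $p\in Q$ an \emph{entry} if $pEp$, and call $q\in Q$ an \emph{exit} if $qFq$.
Since $E=E^n$ for all $n\geq1$, every pair of $E$ factors through an entry, by the
pigeonhole principle. In the same way every pair of $F$ factors through an exit.

Order entries by $p\leq p'$ iff $pEp'$, and exits by $q\leq q'$ iff $q'Fq$. We
identify elements that lie below each other, and order entry--exit pairs
componentwise. For stable $x$ we have $E\lp xF\subseteq\lp x$ and
$E\varepsilon F\subseteq\varepsilon$. So the entry--exit pairs in $\lp x$ form a
downward closed set, and so do those in $\varepsilon$. Together
with~\eqref{eq:absorb}, this makes the choice of representatives irrelevant.

\begin{definition}
A \emph{critical pair} of a stable term $x$ is a maximal entry--exit pair in
$\lp x$ that is not in $\varepsilon$. The set of these pairs is $\Crit(x)$.
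\end{definition}

\begin{lemma}\label{lem:crit}
Let $x$ be stable and $h\in H$.
\begin{enumerate}[(i)]
\itemsep 0pt
\item $\lp x=\varepsilon\cup E\,\Crit(x)\,F$.
\item There are order automorphisms $\tau_h$ of the entries and $\beta_h$ of the
exits such that $p\,\Dn_h\,p'$ iff $\tau_hp\leq p'$, and $q'\,\Up_h\,q$ iff
$\beta_hq\leq q'$.
\item The map $(p,q)\mapsto(\tau_hp,\beta_hq)$ is a bijection from $\Crit(h(x))$
to $\Crit(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\lp x=\varepsilon\cup E\lp xF$ by Lemma~\ref{lem:add}(iii). So a pair
of $\lp x\setminus\varepsilon$ factors through an entry--exit pair in $\lp x$, and
hence through a maximal one. The latter is not in $\varepsilon$, because
$E\varepsilon F\subseteq\varepsilon$.

(ii) Let $p$ be an entry. Since $E=\Dn_hE\Dn_{h^{-1}}$, there is an entry $r$ with
$p\,\Dn_h\,r\,\Dn_{h^{-1}}\,p$. Then $p\,\Dn_h\,p'$ iff $rEp'$, so we can put
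$\tau_hp:=r$. This map is monotone, and $\tau_{h^{-1}}$ is its inverse. Dually,
$\beta_hq$ is an exit $r$ with $q\,\Up_{h^{-1}}\,r\,\Up_h\,q$.

(iii) By Lemma~\ref{lem:add}(iii) for $h$ and for $h^{-1}$, we have
$(p,q)\in\lp{h(x)}$ iff $(\tau_hp,\beta_hq)\in\lp x$. By
Lemma~\ref{lem:add}(ii), we have $(p,q)\in\varepsilon$ iff
$(\tau_hp,\beta_hq)\in\varepsilon$.
\end{proof}

\subsection{Normal form}

Enumerate the critical pairs of $u$ as $(p_i,q_i)$ for $i\in S$.

\begin{theorem}\label{thm:nf}
The entries $p_i$ are pairwise distinct, so $S$ is partially ordered by $i\leq j$
iff $p_i\leq p_j$. There is a partition $S=\SR\uplus\SL$, and for each stable
$x\in\T$ there is a permutation $\pi_x$ of $S$ that restricts to an order
automorphism of each part, such that:
\begin{enumerate}[(i)]
\itemsep 0pt
\item $\Crit(x)=\{(p_i,q_{\pi_x(i)})\mid i\in S\}$, and $\pi_u$ is the identity.
\item If $i\in\SR$, then $p_iR_{01}p_i$, \ $q_iR_{12}p_i$ \ and \ $q_iR_{20}q_i$.\\
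If $i\in\SL$, then $p_iR_{02}p_i$, \ $q_iR_{21}p_i$ \ and \ $q_iR_{10}q_i$.
\item If $i,j$ are in the same part and $(p_i,q_j)\in\lp x$, then
$\pi_x(i)\leq j$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first follow a critical pair through Lemma~\ref{lem:add}(iv).

\begin{claim}\label{cl:split}
Let $x,y\in\T$ be stable, $\lambda:=m(x,\Box)$ and $\rho:=m(\Box,y)$. Every
$(p,q)\in\Crit(m(x,y))$ satisfies the following conjunction or its mirror image:
\[
pR_{01}p,\quad(p,\beta_\rho q)\in\Crit(x),\quad
(\beta_\rho q)\,R_{12}\,(\tau_\lambda p),\quad
(\tau_\lambda p,q)\in\Crit(y),\quad qR_{20}q.
\]
\end{claim}
\noindent\textsc{Proof of Claim.}
Up to mirror image, there is a chain
$p\,R_{01}\,a\,\lp x\,b\,R_{12}\,c\,\lp y\,d\,R_{20}\,q$. Neither $(a,b)$ nor
$(c,d)$ is in $\varepsilon$, since~\eqref{eq:turn} would then put $(p,q)$ in
$\varepsilon$. By Lemma~\ref{lem:crit}(i) and~\eqref{eq:absorb} we may take both
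pairs to be critical.

By~\eqref{eq:through} we have $p\,\Dn_\rho\,a$ and $b\,\Up_\rho\,q$, that is,
$(\tau_\rho p,\beta_\rho q)\leq(a,b)$. The pair on the left is critical for $x$ by
Lemma~\ref{lem:crit}(iii), so equality holds. In the same way
$(\tau_\lambda p,\beta_\lambda q)=(c,d)$. Finally $R_{01}\subseteq E$ gives
$p\leq a=\tau_\rho p$, so $a=p$. Likewise $R_{20}\subseteq F$ gives $d=q$.
\hfill$\blacktriangleleft$

\medskip
Every stable $x\in\T$ is equivalent to $m(x,u)$. So each of its critical pairs is
\emph{rightward}, meaning $pR_{01}p$ and $qR_{20}q$, or \emph{leftward}, the mirror
image. By~\eqref{eq:turn}, a rightward pair has neither $pR_{02}p$ nor $qR_{10}q$.
Hence either component of a critical pair determines its direction, and the
direction determines which alternative of the claim holds. Partition $S$ by
direction. The claim for $x=y=u$ gives (ii).

Suppose that $p_i=p_j$, say with $i,j\in\SR$. Then
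$q_i\,R_{12}\,p_j\,\lp u\,q_j\,R_{20}\,q_j$, so $q_iFq_j$ by~\eqref{eq:through}.
Symmetrically $q_jFq_i$, and therefore $i=j$.

Now let $(p,q)$ be a rightward critical pair of $x$, and let $\lambda:=m(x,\Box)$.
The claim for $m(u,x)$ shows that $p=p_i$ for some $i\in\SR$. The claim for
$m(x,u)$ shows that $(\tau_\lambda p_i,q)=(p_j,q_j)$ for some $j\in\SR$. So $i$
determines $j$, and we put $\pi_x(i):=j$. Leftward pairs are treated in the same
way, using $m(\Box,x)$.

Since $x\equiv\lambda(u)$, the term $x$ has exactly $|S|$ critical pairs. Hence
$\pi_x$ is total. On each part it is induced by an order automorphism of the
entries, so it is an order automorphism of that part. This proves (i).

For (iii), let $i,j\in\SR$. From $p_i\,R_{01}\,p_i\,\lp x\,q_j\,R_{12}\,p_j$ we get
$p_i\,\Dn_\lambda\,p_j$. This says that $p_{\pi_x(i)}\leq p_j$. The other part is
symmetric.
\end{proof}

An index that can pass between the holes in both directions carries no
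information.

\begin{corollary}\label{cor:fixed}
Suppose that $i\in\SL$ and $q_iR_{12}p_i$, or that $i\in\SR$ and $q_iR_{21}p_i$.
Then every $\pi_x$ fixes $i$.
\end{corollary}
\begin{proof}
Consider the first case, and let $j:=\pi_x^{-1}(i)$ and $k:=\pi_x(i)$. In
$m(u,x)\equiv x$ we can glue the chain
\[
p_j\,R_{02}\,p_j\,\lp x\,q_i\,R_{21}\,p_i\,\lp u\,q_i\,R_{12}\,p_i\,\lp x\,
q_k\,R_{21}\,p_k\,\lp u\,q_k\,R_{10}\,q_k .
\]
Theorem~\ref{thm:nf}(iii) gives $i\leq\pi_x(i)$, so $i=\pi_x(i)$.
\end{proof}

\paragraph{Historical remarks and related results.}
Frames are a variant of the patterns of Boja\'nczyk and
Colcombet~\cite{BC06,BC08}, and $\varepsilon$ plays the role of their inner loops.
The insight that walks on such patterns resemble depth-first searches is also
theirs. Here all terms of the stock serve as padding, which makes both sections of
$m$ invertible and leads to additivity. The normalisation in
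Lemma~\ref{lem:frame} is the passage from a quasigroup to an isotopic
loop~\cite{Alb43}. Lemma~\ref{lem:crit}(ii) is the classical description of groups
of binary relations; see~\cite{MP69}.

\section{Tables without finite quotients}\label{sec:tables}

In this section $B$ is a table all of whose homomorphisms to finite groups are
trivial. We first hide the value of a term from one walker, and then from a whole
formula.

\subsection{Terms that carry permutations}

Fix a walker. Let $\T$ be the stock of terms of value $1$, choose a frame $(e,m,u)$,
and keep the notation of Section~\ref{sec:add}. By (unit), unary $\T$-contexts
preserve values. Likewise $m(x,y)$ has value $ab$ if $x,y$ have values $a,b$ and
$ab$ is defined.

Let $\Phi$ be the group of permutations of $S$ that preserve both parts, with the
product
\[
(\nu\nu')(i):=\nu'(\nu(i))\ \text{ for }i\in\SR,\qquad
(\nu\nu')(i):=\nu(\nu'(i))\ \text{ for }i\in\SL.
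\]
A stable term $x$ \emph{carries} $\nu\in\Phi$ if $(p_i,q_{\nu(i)})\in\lp x$ for all
$i\in S$. Theorem~\ref{thm:nf}(ii) and Lemma~\ref{lem:add}(iv) give:
\begin{equation}\label{eq:carry}
\text{if $x$ carries $\nu$ and $y$ carries $\nu'$, then $m(x,y)$ carries
$\nu\nu'$.}
\end{equation}

Stable terms of value $1$ carry a permutation, by Theorem~\ref{thm:nf}. We need
terms of the other values to do the same. They cannot all be put in one stock,
because the multiplication is partial. We can, however, add one involution at a
time.

\begin{lemma}\label{lem:inv}
For every involution $s\in B$, some stable term of value $s$ carries a permutation.
\end{lemma}
\begin{proof}
The terms of value $1$ or $s$ form a stock $\T'\supseteq\T$. A unary $\T'$-context
either preserves these values or exchanges them. Take $f_0$ in the minimal ideal
for $\T'$, and let $g:=(ef_0e)^2$. Then $g$ preserves both values, so $g(u)$ is a
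stable term of $\T$. Let $h\in H$ be the inverse of $m(g(u),\Box)$, so that
$hg(u)\equiv u$.

Let $f$ be a power of $hg$ whose class is idempotent. It lies in the minimal ideal
for $\T'$, it preserves both values, and
\[
ef\equiv f\equiv fe,\qquad f(u)\equiv u .
\]
It follows that $(f,\,f(m(f,f)),\,u)$ is a frame for $\T'$. We mark with a prime the
objects that Section~\ref{sec:add} attaches to this frame. We show that $f(s)$
carries a permutation, by comparing the two normal forms.

Let $\varepsilon_0$ be reachability at the node between the factors of $ef$. Let
$\Dn$ and $\Up$ be reachability downwards and upwards across the middle factor of
$eff$. By gluing,
\begin{gather}
\Dn\varepsilon'\Up\subseteq\varepsilon_0,\qquad\Dn E'\subseteq\Dn,\qquad
F'\Up\subseteq\Up,\label{eq:g1}\\
\varepsilon\cup E\varepsilon_0F\subseteq\varepsilon',\qquad
\varepsilon'E\Dn\subseteq E',\qquad\Up F\subseteq F',\label{eq:g2}\\
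\Up R_{12}\Dn\subseteq R'_{12},\qquad\Up R_{21}\Dn\subseteq R'_{21}.\label{eq:g3}
\end{gather}
Let $x\in\T'$ satisfy $x\equiv f(x)$. Cutting paths of $e(f(x))$ as in
Lemma~\ref{lem:add}(iii) gives $\lp x=\varepsilon_0\cup\Dn\lp x'\Up$. With
Lemma~\ref{lem:crit}(i) and~\eqref{eq:g1}, this becomes
\begin{equation}\label{eq:two}
\lp x=\varepsilon_0\ \cup\
\Dn\,\{(p'_\alpha,q'_{\pi'_x(\alpha)})\mid\alpha\in S'\}\,\Up .
\end{equation}
Call $i\in S$ \emph{free} if $(p_i,q_i)\in\varepsilon_0$. For every other $i$,
equation~\eqref{eq:two} for $x=u$ lets us choose $\alpha(i)\in S'$ with
\[
p_i\,\Dn\,p'_{\alpha(i)}\qquad\text{and}\qquad q'_{\alpha(i)}\,\Up\,q_i .
\]

\beg{claim}\label{cl:onto}
Every $\alpha\in S'$ has the form $\alpha(i)$.
\end{claim}
\noindent\textsc{Proof of Claim.}
The relation $\lp u'$ is the transitive closure of $\lp u\cup\varepsilon'$. Write
$(p'_\alpha,q'_\alpha)$ as a chain of such steps. As $\varepsilon'$ is reflexive and
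transitive and does not contain this pair, there is a first step $(r,r')$ outside
$\varepsilon'$. By Lemma~\ref{lem:crit}(i) and~\eqref{eq:g2}, we have $rEp_i$ and
$q_iFr'$ for some $i$ that is not free.

Then~\eqref{eq:g2} gives $p'_\alpha E'p'_{\alpha(i)}$ and $q'_{\alpha(i)}F'r'$. So
$(p'_{\alpha(i)},r')\in\lp u'$, and the rest of the chain yields
$(p'_{\alpha(i)},q'_\alpha)\in\lp u'$. This pair lies above the maximal pair
$(p'_\alpha,q'_\alpha)$. Hence $p'_\alpha=p'_{\alpha(i)}$, and $\alpha=\alpha(i)$.
\hfill$\blacktriangleleft$

\medskip
Let $\kappa:=\pi'_{f(s)}$.

\begin{claim}
If $\kappa$ moves $\alpha$, then there is exactly one $i$ with $\alpha(i)=\alpha$,
and it has the same direction as $\alpha$.
\end{claim}
\noindent\textsc{Proof of Claim.}
Let $\alpha(i)=\alpha$ with $i\in\SR$. Then
$q'_\alpha\,\Up\,q_i\,R_{12}\,p_i\,\Dn\,p'_\alpha$, so $q'_\alpha R'_{12}p'_\alpha$
by~\eqref{eq:g3}. Corollary~\ref{cor:fixed} for the primed frame shows that
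$\alpha$ is not leftward. The case $i\in\SL$ is symmetric.

If also $\alpha(j)=\alpha$, then $i$ and $j$ are therefore in the same part.
By~\eqref{eq:two}, both $(p_i,q_j)$ and $(p_j,q_i)$ are in $\lp u$.
Theorem~\ref{thm:nf}(iii) gives $i\leq j\leq i$.
\hfill$\blacktriangleleft$

\medskip
If $i$ is free or $\kappa$ fixes $\alpha(i)$, put $\nu(i):=i$. Otherwise let
$\nu(i)$ be the unique $j$ with $\alpha(j)=\kappa(\alpha(i))$. By the claims
$\nu\in\Phi$, and by~\eqref{eq:two} the term $f(s)$ carries $\nu$. This term is
stable and has value $s$.
\end{proof}

\begin{proposition}\label{prop:walker}
For every walker there are terms $(x_b)_{b\in B}$ with the same diagram such that
$x_b$ has value $b$.
\end{proposition}
\begin{proof}
Let $N_b\subseteq\Phi$ be the set of permutations carried by some stable term of
value $b$. By~\eqref{eq:carry}, $N_aN_b\subseteq N_{ab}$ whenever $ab$ is defined.
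By Lemma~\ref{lem:inv} and (generation), no $N_b$ is empty. In particular, $N_1$ is
a subgroup of the finite group $\Phi$.

From $N_bN_{\bar b}\subseteq N_1$ we get $|N_b|\leq|N_1|$. For $\nu\in N_b$, both
$N_1\nu$ and $\nu N_1$ are contained in $N_b$, so both equal $N_b$. Thus
$b\mapsto N_b$ is a homomorphism from $B$ to the normaliser of $N_1$ modulo $N_1$.
By our assumption on $B$ it is trivial. So for each $b$ there is a stable term $x_b$
of value $b$ that carries the identity.

Lemma~\ref{lem:crit}(i) gives $\lp u\subseteq\lp{x_b}$. By Lemma~\ref{lem:add}(v),
the diagram of $u$ is included in that of $x_b$, for every $b$.

For the converse inclusion, consider $y:=m(x_b,x_{\bar b})$. It is a stable term of
$\T$ that carries the identity. Theorem~\ref{thm:nf}(iii) gives $\pi_y(i)\leq i$ for
all $i$. So $\pi_y$ is the identity, and $y\equiv u$. By monotonicity, the diagram of
$x_b\equiv m(x_b,u)$ is included in that of $y$. Hence $x_b\equiv u$.
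\end{proof}

\subsection{From walkers to \fotc}

Nested negations are handled by letting each walker read the results of the earlier
ones.

\begin{definition}
A \emph{scheme} annotates each node $v$ of a term with a pair
$(a(v),\theta(v))\in A\times\Theta$, where $A$ and $\Theta$ are finite. The
\emph{summary} $a(v)$ is computed by a total deterministic bottom-up automaton. At
the root, $\theta$ has a fixed value $\theta_0$. At the $i$-th child of $v$, it is a
function of $i$, of $\theta(v)$, and of the summaries of the two children of $v$.

A scheme \emph{captures} a node expression if the truth of the expression at a node
is a function of the annotation of that node. It is \emph{blind} if there are terms
$(t_b)_{b\in B}$ with the same summary such that $t_b$ has value $b$.
\end{definition}

\begin{lemma}\label{lem:scheme}
Every node expression of Regular XPath(W) is captured by a blind scheme.
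\end{lemma}
\begin{proof}
Begin with the scheme in which $a(v)$ is the label of $v$ if $v$ is a leaf, and a
fixed symbol otherwise, while $\theta(v)$ says whether $v$ is the root, a left child
or a right child. The terms $1\cdot b$ show that it is blind. We refine it once for
each subexpression, from the inside out.

Boolean operations need no refinement. Neither does $\mathsf W\varphi$: its truth at
$v$ is the truth value that $\varphi$ takes on the annotation $(a(v),\theta_0)$. So
consider $\exists\gamma$, where the tests of $\gamma$ are captured by a blind scheme.

\medskip\noindent\textit{The refined scheme.}
Take a nondeterministic word automaton for $\gamma$ with initial state $q_0$. Add a
state $q_\top$ that is entered from the final states and may move along all edges.
This defines a graph like that of a walker, except that the tests at $v$ contribute
arcs, inside the copy of $Q$ at $v$, that depend on the annotation of $v$. The
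expression $\exists\gamma$ holds at $v$ iff $q_0$ at $v$ reaches $q_\top$ at $v$.

Let $a^+(v)$ consist of $a(v)$ and, for each $\theta\in\Theta$, the diagram that the
subtree at $v$ has when $\theta(v)=\theta$. Let $\theta^+(v)$ consist of $\theta(v)$
and the reachability relation at $v$ through the arcs contributed by nodes outside
that subtree. These data are computed bottom-up and top-down as required. They form
a scheme that refines the old one and captures $\exists\gamma$.

\medskip\noindent\textit{Blindness.}
Let $(t_b)_{b\in B}$ witness that the old scheme is blind. Call two terms equivalent
if they have the same old summary. Call two unary contexts equivalent if they induce
the same map $A\to A$ from hole to root, and the same map $\Theta\times A\to\Theta$
from root to hole, where the second argument is the summary at the hole. This is a
finite congruence. Let $(e,m,u)$ now denote a frame, with respect to it, for the
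stock generated by $t_1$. Let $c$ be the summary of $u$.

Obtain $u_b$ from $u$ by replacing one of its constituent copies of $t_1$ with $t_b$.
Then $u_b$ has value $b$ and summary $c$. For a term $t$, obtain $\sigma(t)$ by
replacing each inner node with a copy of $m$, and each leaf $b$ with $u_b$. We call
these copies \emph{blocks}. The term $\sigma(t)$ has summary $c$, and if $t$ has a
value then $\sigma(t)$ has the same value.

When both holes of $m$ have summary $c$, passing from its root to either hole applies
one and the same idempotent map $\eta:\Theta\to\Theta$, namely that of $e$. So if the
root of $\sigma(t)$ receives $\theta\in\eta(\Theta)$, then the root of every block is
annotated $(c,\theta)$. The arcs inside a block then depend only on $\theta$ and on
which of $m$ and the $u_b$ it is. The diagrams of the blocks therefore define a
walker $W_\theta$, whose diagram on $t$ is the diagram of $\sigma(t)$ for $\theta$.

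Apply Proposition~\ref{prop:walker} to the disjoint union of the walkers $W_\theta$,
$\theta\in\eta(\Theta)$, to get terms $x_b$. The term $m(u,\sigma(x_b))$ has value
$b$. Whatever $\theta$ its root receives, the subterm $\sigma(x_b)$ receives
$\eta(\theta)$. Hence its summary $a^+$ does not depend on $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tables}]
(ii) Suppose that $L_B$ is definable in \fotc. By Fact~\ref{fact:xpath} and
Lemma~\ref{lem:scheme}, membership in $L_B$ is a function of the summary in some
blind scheme. But $t_1\in L_B$, while $t_b\notin L_B$ for $b\neq1$.

(i) Here $B$ is instead a table embedded in a finite group $K$. For a node $v$, let
$\Pi(v)\in K$ be the left-to-right product of the leaves below $v$. A term is in
$L_B$ iff $\Pi$ is $1$ at the root and, for every inner node with children
$v_1,v_2$, the pair $(\Pi(v_1),\Pi(v_2))$ is in the domain of the table.

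The automaton visits the inner nodes in depth-first order. At each of them it drops
the pebble and computes $\Pi(v_1)$ and $\Pi(v_2)$ by traversing the two subtrees. The
pebble tells it when a traversal has ended. It checks the condition, lifts the pebble
and continues.
\end{proof}

\paragraph{Historical remarks and related results.}
Hiding one level of nesting at a time by substituting patterns is the strategy
of~\cite{BSSS06,tCS10}, where it is applied to fixed languages. Here the walker is
defeated by a property of the table, and that property turns out to be undecidable.

\section{Undecidability}

\subsection{Central involutions}

An element of a group \emph{survives} if it is nontrivial in some finite quotient.

\begin{fact}[\cite{Slo81}; see also \cite{BW15}]\label{fact:slob}
It is undecidable, given a finite group presentation and a word $w$ in its
generators, whether $w$ survives.
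\end{fact}

\begin{lemma}\label{lem:central}
It is undecidable whether $z$ survives, given a finitely presented group $G_1$ with a
central generator $z$ such that $z^2=1$.
\end{lemma}
\begin{proof}
Given $G$ and $w$, add generators $s,t,z$ and relations saying that $z$ is central,
$z^2=1$, $[s,t]=1$ and $[wsw^{-1},t]=z$. In any quotient where $w=1$ we have $z=1$.

Conversely, let $w\neq1$ in a finite quotient $K$ of $G$. Let $K$ act on
$\mathbb F_2^K\times\mathbb F_2$ by left translation of the coordinates of the first
factor. Let $s$ add $1$ to the coordinate indexed by $1\in K$, and put
$t(v,c):=(v,c+v_w)$ and $z(v,c):=(v,c+1)$. Then $wsw^{-1}$ adds $1$ to the coordinate
indexed by $w$. All relations hold, and $z\neq1$.
\end{proof}

\subsection{Definability in \fotc}

\begin{lemma}\label{lem:invgroup}
Given a finite presentation in which the square of every generator is a relator, it
is undecidable whether the group has a nontrivial finite quotient.
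\end{lemma}
\begin{proof}
Let $G_1$ and $z$ be as in Lemma~\ref{lem:central}. Let $X$ consist of $z$ and of new
letters $x_a,y_a$ for every other generator $a$ of $G_1$. The group $G_2$ is generated
by $X$, a letter $c$, and letters $k_x$ for $x\in X$. Its relators are:
\begin{itemize}
\itemsep 0pt
\item the squares of all generators;
\item the relators of $G_1$, with $x_ay_a$ in place of each $a\neq z$;
\item $(xk_x)^3$ and $(ck_x)^3$, for $x\in X$.
\end{itemize}
In a quotient of $G_2$, if one of $x,k_x,c$ is trivial then so are the other two. So
$z=1$ makes all generators trivial. If $z$ does not survive in $G_1$, then $G_2$
therefore has no nontrivial finite quotient.

Conversely, let $z\neq1$ in a finite quotient $K$ of $G_1$. Embed $K$ in
$\mathrm{Sym}(K)\times\langle c\rangle$, where $c$ has order two. Every permutation is
a product of two permutations of order at most two. Multiplying both factors by $c$,
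we write each $a$ as $x_ay_a$. Now all $x\in X$ have order two and commute with $c$.

We provide the elements $k_x$ one at a time. If $x=c$, take $k_x:=c$. Otherwise
$\langle x,c\rangle$ is isomorphic to the subgroup $\langle(12),(34)\rangle$ of
$S_4$. Let the current finite group and $S_4$ both act freely on one finite set. Two
free actions of $\langle x,c\rangle$ on that set are conjugate, so we can arrange that
$x$ acts as $(12)$ and $c$ as $(34)$. Take $k_x:=(23)$, and continue in the symmetric
group of the set. This yields a finite quotient of $G_2$ in which $z\neq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be presented as in Lemma~\ref{lem:invgroup}. We may write the relators without
inverses. Let $V$ be the set of all factors of the relators and of their reversals,
including the empty word. It contains the generators.

Consider an equivalence on $V$ with at least two classes, in which all relators are
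equivalent to the empty word. Let $1$ be the class of the empty word, and declare
\[
[v][w]=[vw]\ \text{ if }vw\in V,\qquad[v][v^{\mathrm{rev}}]=1 .
\]
If this assigns at most one product to each pair of classes, the classes form a table.
Indeed, the generators are involutions and every word of $V$ is evaluated letter by
letter. We can list the finitely many tables $B$ obtained in this way, together with
automata for the languages $L_B$.

Suppose that $G$ has a nontrivial finite quotient $K$. The kernel of the map $V\to K$
gives a table in the list that embeds in $K$. By Theorem~\ref{thm:tables}(i), its
language is in $\mathcal C$.

Suppose that $G$ has no nontrivial finite quotient. A homomorphism from a listed table
to a finite group sends the generators to elements that satisfy all relators of $G$.
So it is trivial. By Theorem~\ref{thm:tables}(ii), no listed language is in
$\mathcal C$.

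An algorithm for membership in $\mathcal C$ would thus contradict
Lemma~\ref{lem:invgroup}.
\end{proof}

\subsection{Streaming validation}

A streaming automaton already reads the tree in depth-first order, so
Section~\ref{sec:add} is not needed for it. On the other hand, it has no pebble with
which to check that all products are defined. We therefore encode the group in a
different way.

\begin{definition}
A \emph{square system} has finite disjoint sets of \emph{rows} and \emph{columns}, an
unknown $h(j,k)$ for each row $j$ and column $k$, and finitely many equations
\[
h(i,o)\,h(i',o)^{-1}\,h(i',o')\,h(i,o')^{-1}=\zeta^{\omega},
\]
where $i\neq i'$ are rows, $o\neq o'$ are columns, and $\omega\in\{0,1\}$. It is
\emph{solvable} if it has a solution in some finite group with a central element
$\zeta$ of order two.
\end{definition}

\begin{lemma}\label{lem:square}
Solvability of square systems is undecidable.
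\end{lemma}
\begin{proof}
Let $G_1$ and $z$ be as in Lemma~\ref{lem:central}. By naming inverses and prefixes of
relators, we bring all relations into the form $ac=d$, with letters from a finite set
$C$ that consists of the generators and $1$. Add the condition $z=\zeta$. All
conditions now have the form $ab^{-1}cd^{-1}=\zeta^\omega$ with $a,b,c,d\in C$. They
can be met in a finite group with a central $\zeta$ of order two iff $z$ survives.

The system has a row $0$ and a column for each element of $C$. For each condition it
has two further rows $i,i'$, two further columns $o,o'$, and the equation on them with
exponent $\omega$.

Replacing each $h(j,k)$ by $g_j\,h(j,k)\,g'_k$ preserves solutions of any square
system. So we may assume that row $0$ and column $1$ are constantly $1$. An equation
with $\omega=0$ that involves row $0$ then says that two entries of one row are equal.
One that involves column $1$ says that two entries of one column are equal.

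With such equations, require that each column $a\in C\setminus\{1\}$ be constant
outside row $0$. For each condition, also require that $h(i,o)$, $h(i',o)$,
$h(i',o')$, $h(i,o')$ equal $h(i,a)$, $h(i',b)$, $h(i',c)$, $h(i,d)$ respectively. The
resulting system is solvable iff the conditions can be met.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
Fix a square system in which some equation has $\omega=1$, as in the last proof. Let
$\mu$ be an equation, written as in the definition. For a row $j$ and a column $k$ of
$\mu$, put $\mathrm{wt}(\mu,j,k):=\omega$ if $(j,k)=(i,o)$, and $0$ otherwise. Then
$\mu$ holds iff there are group elements $\alpha(\mu,j)$ and $\beta(k,\mu)$ with
\begin{equation}\label{eq:corner}
\alpha(\mu,j)\,h(j,k)\,\beta(k,\mu)=\zeta^{\mathrm{wt}(\mu,j,k)}
\quad\text{for all four pairs }(j,k).
\end{equation}
Indeed, the three instances with $(j,k)\neq(i,o)$ can always be met, and given these
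the fourth is equivalent to $\mu$.

A \emph{forest} is a possibly empty sequence of cells. A \emph{cell} is a tree whose
root is labelled by an equation $\mu$ and has two children. The first is labelled by a
row $j$ of $\mu$, the second by a column $k$ of $\mu$, and below each of them there is
a forest. The \emph{parity} of a forest is the sum modulo $2$ of $\mathrm{wt}(\mu,j,k)$
over its cells at all depths. Let $L$ consist of the trees with a special root label
$r$ above a forest of even parity. This language is effectively regular. We show that
it is streamable iff the system is solvable. We write $a$ and $\bar a$ for the opening
and closing tags of a label $a$.

\medskip\noindent\fbox{$\Leftarrow$}
In a document, the shape of the tree can be checked on consecutive tags:
\begin{itemize}
\itemsep 0pt
\item the tag $r$ occurs exactly at the start;
\item after $\mu$ comes a row of $\mu$;
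\item after the closing tag of a row comes the opening tag of a column;
\item after $\bar k$, for a column $k$, comes $\bar\mu$ for an equation $\mu$ with
column $k$;
\item any other tag, unless it is last, is followed by a closing tag or by the opening
tag of an equation.
\end{itemize}
Given a solution, the automaton also multiplies a register by $\alpha(\mu,j)$ at each
factor $\mu j$, by $h(j,k)$ at each $\bar jk$, and by $\beta(k,\mu)$ at each
$\bar k\bar\mu$. Since $\zeta$ is central, \eqref{eq:corner} shows by induction that a
forest contributes $\zeta$ raised to its parity.

\medskip\noindent\fbox{$\Rightarrow$}
Let $\gamma$ be the morphism onto the transition monoid $M$ of a deterministic
automaton that validates $L$. The images of forests form a submonoid $M_0$, and the
image of a forest determines its parity. Let $e$ be an idempotent in the minimal ideal
of $M_0$. Then $P:=eM_0e$ is a group, and its even elements form a subgroup $P_0$ of
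index two. Put
\[
\alpha(\mu,j):=e\,\gamma(\mu j)\,e,\qquad h(j,k):=e\,\gamma(\bar jk)\,e,\qquad
\beta(k,\mu):=e\,\gamma(\bar k\bar\mu)\,e
\]
for $j$ a row and $k$ a column of $\mu$, and omit the arguments. For $p,p'\in P$, the
element $\alpha\,p\,h\,p'\beta$ is in $P$. Its parity is the sum of
$\mathrm{wt}(\mu,j,k)$ and the parities of $p$ and $p'$.

In particular $\alpha h\beta$ is a unit of the finite monoid $eMe$, so $\alpha$, $h$
and $\beta$ are units. Let $\Gamma$ be the group generated by $P$ and all these
elements. The identities
\[
\alpha p\alpha^{-1}=(\alpha ph\beta)(\alpha h\beta)^{-1},\qquad
(\alpha h)p(\alpha h)^{-1}=(\alpha hp\beta)(\alpha h\beta)^{-1}
\]
show that $\alpha$ and $\alpha h$ normalise both $P$ and $P_0$. So does
$\alpha h\beta\in P$. Hence $P$ and $P_0$ are normal in $\Gamma$.

The normal subgroup $P/P_0$ of $\Gamma/P_0$ has order two, so its generator $\zeta$ is
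central. The equations~\eqref{eq:corner} hold in $\Gamma/P_0$, and the system is
solvable. Lemma~\ref{lem:square} completes the proof.
\end{proof}

\paragraph{Historical remarks and related results.}
Bridson and Wilton~\cite{BW15} proved that the existence of a nontrivial finite
quotient is undecidable. Lemma~\ref{lem:invgroup} is a version of this for groups
generated by involutions. Listing all quotients of a finite piece of the group follows
their work on permutoids~\cite{BW17}. Slofstra~\cite{Slo19} uses central involutions
to encode undecidable problems in another setting. A link between streaming validation
and the word problem for finite groups was noticed by Segoufin and
Sirangelo~\cite{SS07}.

\section{Conclusions and open problems}

We have obtained the following results.
\begin{enumerate}
\itemsep 0pt
\item On a frame, a walker is completely additive in each subtree and acts by
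permutations (Section~\ref{sec:add}).
\item Definability is undecidable for every class between deterministic one-pebble
automata and \fotc\ (Theorem~\ref{thm:main}).
\item Streamability of regular tree languages is undecidable
(Theorem~\ref{thm:stream}).
\end{enumerate}

\paragraph{Open questions.}
Two neighbouring problems are not settled by our proofs.
\begin{itemize}
\item \textit{Automata without pebbles}: Is it decidable whether a regular language is
recognised by a plain tree-walking automaton? Theorem~\ref{thm:tables}(ii) applies to
these automata, but the proof of part (i) uses the pebble.
\item \textit{Plain DTDs}: The languages in Theorem~\ref{thm:stream} need a parity bit
that is not part of the labels, so they are given by specialised DTDs. Is
streamability decidable for DTDs without specialisation?
\end{itemize}

\end{document}
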